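# Real locus configurations and the integrability of deformed Calogero–Moser operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the real locus configurations of Chalykh, Feigin and Veselov in every rank at least three. An irreducible one is a Coxeter configuration or one of the deformed root systems $A_n(k)$, $C_n(m,l)$. We also prove, for arbitrary coupling constants, that the Berest–Chalykh sufficient conditions for complete integrability of a rational Calogero–Moser type operator are necessary. Together these results list all irreducible completely integrable operators of this type with real singular hyperplanes, integer multiplicities and rank at least three. They also solve Hadamard's problem in the corresponding class of wave equations.

## 1. Introduction

A *configuration* $\mathcal A$ is a finite set of pairwise non-proportional nonzero vectors $\alpha\in\mathbb R^n$ with nonzero couplings $c_\alpha\in\mathbb C$. It defines the operator
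$$L=\Delta-u,\qquad u(x)=\sum_{\alpha\in\mathcal A}\frac{c_\alpha|\alpha|^2}{(\alpha,x)^2}.$$
Only the hyperplanes $\alpha^\perp$ matter, so we rescale vectors freely. The *rank* of $\mathcal A$ is the dimension of its span. It is *irreducible* if it is not a union of two nonempty orthogonal parts. A vector $\alpha\in\mathcal A$ is a *mirror* if the reflection $s_\alpha$ preserves the hyperplanes and their couplings. The configuration is *Coxeter* if every vector is a mirror.

Let $\mathcal O$ be the ring of rational functions with poles only on the hyperplanes. We call $L$ *completely integrable* if it commutes with $n$ commuting differential operators over $\mathcal O$ whose principal symbols are constant in $x$ and algebraically independent. Taniguchi [T2] states the classification of such operators as his final objective.

Suppose $c_\alpha=m_\alpha(m_\alpha+1)$ for a positive integer $m_\alpha$, called the *multiplicity*. The *locus condition* at $\alpha$ is that $u(x)-u(s_\alpha x)$ vanishes to order at least $2m_\alpha+1$ along $\alpha^\perp$. Equivalently,
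$$\sum_{\beta\ne\alpha}\frac{c_\beta|\beta|^2(\alpha,\beta)^{2j-1}}{(\beta,x)^{2j+1}}=0\quad\text{on }\alpha^\perp,\qquad j=1,\dots,m_\alpha. \tag{1}$$
If all couplings have this form and (1) holds for every $\alpha$, then $\mathcal A$ is a (real) *locus configuration* [CFV].

Coxeter configurations with integer multiplicities are examples. Chalykh, Feigin and Veselov found two more series. Let $k\ge2$ be an integer, let the $e_i$ be orthonormal, and let $f$ be orthogonal to them with $|f|^2=k$.

- $A_n(k)$ consists of $e_i-e_j$ with multiplicity $k$ and $e_i-f$ with multiplicity $1$, where $1\le i,j\le n$.
- $C_n(m,l)$ consists of $e_i\pm e_j$, $e_i$, $f$ and $e_i\pm f$ with multiplicities $k$, $m$, $l$ and $1$, where $1\le i,j\le n-1$. Here $2m+1=k(2l+1)$ and $l\ge0$. The vector $f$ is omitted if $l=0$.

### Previous results

Locus configurations are exactly the configurations that admit a Baker–Akhiezer function in the sense of [CFV], and they give wave equations satisfying Huygens' principle. Their classification was posed in [CFV]. In rank two they are described by the trigonometric Wronskians of Berest and Lutsenko [BL, B, CFV]. Muller [M] and Feigin and Johnston [FJ] constructed real planar examples, and Muller asked whether every line of multiplicity greater than one is a mirror.

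In higher rank, classifications were known only within special classes, such as prescribed types of vectors [CV2] or generalized root systems [SV]. The general problem is recorded as open in [FJ, BC]. For the related real $\vee$-systems, de Borbon, Panov and Veselov [BPV] recently obtained the classification in rank three for at most 27 vectors.

For general couplings, Taniguchi proved that non-integer multiplicities force reflection symmetry of the symbols [T1]. In the plane he derived the first two equations (1) and analysed configurations of at most four lines [T2]. Berest and Chalykh [BC] proved that condition (b) of Theorem B below is sufficient for complete integrability.

### New results

**Theorem A.** *Every irreducible real locus configuration of rank $n\ge3$ is Coxeter, or is isometric to $A_n(k)$ or $C_n(m,l)$.*

**Theorem B.** *For arbitrary nonzero couplings the following are equivalent.*

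*(a) $L$ is completely integrable.*

*(b) Every $\alpha\in\mathcal A$ is a mirror, or has positive integer multiplicity and satisfies (1).*

Thus Theorem A lists all irreducible completely integrable $L$ with integer multiplicities and rank at least three.

The proof of Theorem A rests on a structure theorem that is new already in rank two. Let $\mathcal A^-$ be obtained from $\mathcal A$ by lowering every multiplicity by one and discarding the vectors of multiplicity zero.

**Theorem C.** *Let $\mathcal A$ be a real locus configuration. Then $\mathcal A^-$ is a locus configuration. If $\alpha\in\mathcal A$ and $s_\alpha$ preserves $\mathcal A^-$ with its multiplicities, then $\alpha$ is a mirror of $\mathcal A$. In particular, every vector of maximal multiplicity is a mirror.*

Section 6 gives the application to Hadamard's problem.

We do not classify complex configurations, for which further examples exist [CFV, CV2]. For non-integer multiplicities, Theorem B is a criterion and not an explicit list. Theorem A answers the analogue of Muller's question for irreducible configurations of rank at least three, but we do not settle that question in rank two.

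## 2. Proof of Theorem B

Assume (b). The mirrors generate a finite reflection group $W$. Every reflection in $W$ is conjugate to a generator, so $\mathcal A$ contains the roots of $W$. Thus $\mathcal A$ is a "locus configuration of type $W$". For these, the main theorem of [BC, §3] provides a commutative algebra of operators over $\mathcal O$ that contains $L$ and has $n$ algebraically independent constant principal symbols. This proves (a).

Now assume (a), with operators $P_i$ and principal symbols $p_i$. Taking homogeneous components, we may assume that $P_i$ is homogeneous of degree $-\deg p_i$ under dilations.

**Step 1: a formal eigenfunction with rational coefficients.** Fix a chamber $C$ of the arrangement and a point $\xi\in C$ at which the gradients $\nabla p_i(\xi)$ are independent. Write $\partial_\xi=\xi\cdot\nabla_x$. On $C$ define
$$\psi_0=1,\qquad \psi_{j+1}(x)=\tfrac12\int_0^\infty (L\psi_j)(x+s\xi)\,ds .$$
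By induction the integrals converge, and $\psi_j$ is smooth and homogeneous of degree $-j$. The formal sum $\psi=\sum\psi_j$ satisfies $(L+2\partial_\xi)\psi=0$.

A formal solution of this equation whose terms all have negative degree is zero. Indeed, its first nonzero term would be constant along the rays $x+s\xi$ and would tend to zero along them.

For $P=P_i$ and $p=p_i$ write
$$e^{-(\xi,x)}Pe^{(\xi,x)}=p(\xi)+P^{(1)}+P^{(2)}+\cdots,$$
where $P^{(r)}$ has degree $-r$ and $P^{(1)}=\nabla p(\xi)\cdot\nabla_x+a(x)$. This operator commutes with $L+2\partial_\xi$, so $\sum_{r\ge1}P^{(r)}\psi=0$. The term of degree $-1$ gives $a=0$. The others give
$$\nabla p(\xi)\cdot\nabla\psi_j=-\sum_{r\ge2}P^{(r)}\psi_{j+1-r}.$$
If $\psi_0,\dots,\psi_{j-1}\in\mathcal O$, these equations for $p_1,\dots,p_n$ show that all partial derivatives of $\psi_j$ lie in $\mathcal O$. Euler's identity then gives $\psi_j\in\mathcal O$. So every $\psi_j$ is rational.

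**Step 2: expansion at a hyperplane.** Fix $\alpha$ and choose orthonormal coordinates $(t,y)$ with $\alpha^\perp=\{t=0\}$ and $t>0$ on $C$. Rescale $\xi$ so that $\xi=(1,\eta)$. Write
$$u=c\,t^{-2}+\sum_{i\ge0}u_i(y)t^i .$$
The recursion $2\partial_\xi\psi_{j+1}=-L\psi_j$ shows that $\psi_j$ has a pole of order at most $j$ along $t=0$. Hence
$$\Psi=e^z\sum_j\varepsilon^j\psi_j(\varepsilon z,y)\in e^z\,\mathbb C(y)((z^{-1}))[[\varepsilon]].$$
With primes denoting $z$-derivatives,
$$\Psi''=(1+cz^{-2}+V)\Psi,\qquad V=-2\varepsilon\,\eta\cdot\nabla_y-\varepsilon^2\Delta_y+\sum_i\varepsilon^{i+2}u_i(y)z^i .$$
At $\varepsilon=0$ the series $\Psi$ is the unique formal solution $b(z)=e^z(1+O(z^{-1}))$ of $b''=(1+cz^{-2})b$.

Split $V=V_++V_-$ into its even and odd parts in $z$. We construct an operator-valued solution of
$$\Phi''=\Phi\circ(1+cz^{-2}+V_+)$$
using Olver's ansatz [O, Ch. 12]. Put $\tilde b(z)=b(-z)$ and $\Phi=\tilde bF+\tilde b'G$. It suffices to solve
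$$F''+2G'+2cz^{-1}(G/z)'=FV_+,\qquad 2F'+G''=GV_+ .$$
At each order in $\varepsilon$ we take $F$ to be an even and $G$ an odd polynomial in $z$, whose coefficients are differential operators in $y$. The left sides are $(2G',2F')$ plus terms that lower the degree by at least two. They therefore map (even, odd) pairs of polynomials onto (even, odd) pairs. Since $V_+=O(\varepsilon)$, we can solve order by order, starting from $(F,G)=(1,0)$.

**Step 3: a residue.** We have $(\Phi\Psi'-\Phi'\Psi)'=\Phi V_-\Psi$. So the coefficient of $z^{-1}$ in $\Phi V_-\Psi$ vanishes.

If $u_i=0$ for all odd $i$, then $\alpha$ is a mirror. Otherwise let $u_{2q-1}$ be the first nonzero odd coefficient. Write $w=b(z)b(-z)=\sum_j\kappa_jz^{-2j}$. The term $\varepsilon^{2q+1}z^{-1}$ gives $u_{2q-1}\kappa_q=0$, so $\kappa_q=0$.

As a product of two solutions, $w$ satisfies $w'''=4(1+cz^{-2})w'-4cz^{-3}w$. Therefore
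$$\kappa_0=1,\qquad \kappa_{j+1}=\frac{2j+1}{2j+2}\,\bigl(j(j+1)-c\bigr)\,\kappa_j .$$
Thus $c=m(m+1)$ for an integer $m$ with $1\le m<q$. Since $2q-1\ge2m+1$, the locus condition holds at $\alpha$. ∎

## 3. Pencils

From now on $\mathcal A$ is a real locus configuration. A *subsystem* is the intersection of $\mathcal A$ with a linear subspace, and a *pencil* is a subsystem of rank two. Separating the poles in (1) shows that a configuration is a locus configuration if and only if all its pencils are [CFV, Theorem 4.1]. Also, $\alpha$ is a mirror if and only if it is a mirror of every pencil containing it.

View a pencil as a set of lines in a plane, with polar angles $\theta_i\bmod\pi$ and multiplicities $m_i$. Put
$$M=\sum m_i,\qquad U(\theta)=\sum\frac{m_i(m_i+1)}{\sin^2(\theta-\theta_i)},\qquad\delta(\theta)=\prod\sin^{m_i}(\theta-\theta_i).$$
The locus conditions say that $U(\theta_i+t)$ has no odd terms of degree less than $2m_i+1$.

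By Frobenius' method (see [DG] and [CFV, §2]), all solutions of $-y''+Uy=\nu^2y$ are then meromorphic. At $\theta_i$ a nonzero solution has order $-m_i$ or $m_i+1$, and $t^{m_i}y(\theta_i+t)$ has no odd terms of degree less than $2m_i+1$.

**Proposition 3.1.** *The function $1/\delta$ solves $-y''+Uy=M^2y$.*

The proof is a winding number count, suggested by the index counts of Grinevich and Novikov [GN].

*Proof.* Put $w=e^{2i\theta}$ and expand $U=\sum_{j\ge1}U_jw^j$ near $w=0$. For $\nu>0$ there is a solution
$$y_\nu=e^{i\nu\theta}R_\nu(w),\qquad R_\nu=\sum_{r\ge0}a_rw^r,\qquad a_0=1,\quad 4r(r+\nu)a_r=-\sum_{j\ge1}U_ja_{r-j}.$$
Near $w=\infty$, for non-integer $\nu$, a basis of solutions is $e^{\pm i\nu\theta}(1+O(w^{-1}))$. Comparing multipliers under $\theta\mapsto\theta+\pi$ shows that $R_\nu$ is bounded at infinity. Hence
$$R_\nu=Q_\nu/Q,\qquad Q(w)=\prod(1-we^{-2i\theta_i})^{m_i},$$
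where $Q_\nu$ is a polynomial of degree at most $M$. By continuity this holds for all $\nu>0$. The coefficients of $Q_\nu$ are rational in $\nu$, and $Q_\nu\to Q$ as $\nu\to\infty$. Note that
$$y_\nu\delta=\text{const}\cdot e^{i(\nu-M)\theta}Q_\nu(e^{2i\theta}). \tag{2}$$

Let $\rho(\nu)=R_\nu(\infty)$ and $\bar y_\nu(\theta)=\overline{y_\nu(\bar\theta)}$. Evaluating the Wronskian of $y_\nu$ and $\bar y_\nu$ at $w=0$ and at $w=\infty$ shows that $\rho$ is real and that
$$\operatorname{Im}(y_\nu'\bar y_\nu)=\nu\rho(\nu)\quad\text{on the real axis}. \tag{3}$$
Also $\rho(\nu)\to1$ as $\nu\to\infty$.

*For large $\nu$, all zeros of $Q_\nu$ lie in $|w|>1$.* Fix $i$ and write $m=m_i$, $t=\theta-\theta_i$. The function $t^mR_\nu$ is holomorphic in $(t,\nu^{-1})$ near the origin. In the expansion $R_\nu=\sum\chi_j(\theta)\nu^{-j}$ we have $\chi_0=1$ and $2i\chi_{j+1}'=U\chi_j-\chi_j''$. Thus $\chi_j=h_jt^{-j}+O(t^{1-j})$, where
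$$h_0=1,\qquad -2i(j+1)h_{j+1}=\bigl(m(m+1)-j(j+1)\bigr)h_j .$$
On setting $t=z/\nu$, the function $z^mR_\nu$ converges locally uniformly to the polynomial $\sum_{j\le m}h_jz^{m-j}$. Its $m$ zeros are those of the Macdonald function $K_{m+1/2}(-iz)$. They lie in $\operatorname{Im}z<0$, because $K_{m+1/2}$ has no zeros in the closed right half-plane [W, §15.7]. Summing over $i$ accounts for all $M$ zeros of $Q_\nu$.

*The function $\rho$ vanishes somewhere on $[M,\infty)$.* Suppose not. Then $y_\nu$ and $\bar y_\nu$ are independent for all $\nu\ge M$. It follows that $Q_\nu$ has no zero on $|w|=1$. Indeed, both solutions would vanish at the corresponding real point, whether or not it is some $\theta_i$, and so would be proportional.

By continuity in $\nu$, the polynomial $Q_M$ has no zero in $|w|\le1$. But $\rho(M)>0$, so by (2) and (3) the argument of $Q_M$ strictly increases along the unit circle. This contradicts the argument principle.

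So $y_\nu$ and $\bar y_\nu$ are proportional for some $\nu\ge M$. The entire function (2) is bounded in the upper half-plane, and hence also in the lower one. It is therefore constant, and $\nu=M$. ∎

**Proof of Theorem C.** It suffices to treat a pencil. By Proposition 3.1, the function $\log(t^{-m_i}\delta(\theta_i+t))$ has no odd terms of degree less than $2m_i+1$. Its linear term gives
$$\sum_{j\ne i}m_j\cot(\theta_i-\theta_j)=0. \tag{4}$$
The potential of $\mathcal A^-$ is $U^-=U+2(\log\delta)''$. It has no odd terms of degree less than $2m_i-1$ at $\theta_i$. So $\mathcal A^-$ is a locus configuration.

Proposition 3.1 also gives
$$\delta''=(U^--M^2)\,\delta. \tag{5}$$
(For their examples, this Darboux transformation appears in [FJ].) If reflection in $\theta_i$ preserves $U^-$, then $\delta(\theta)$ and $\delta(2\theta_i-\theta)$ both solve (5) and vanish at $\theta_i$. They are therefore proportional, so $\theta_i$ is a mirror. The last assertion follows by induction on the maximal multiplicity. ∎

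Call a vector or line *light* if its multiplicity is $1$, and *heavy* otherwise. We describe a pencil by its cyclic list of multiplicities. A *gap* is the angle between consecutive lines. By Theorem C, a pencil of light lines has equal gaps.

**Lemma 3.2.** *Consider a pencil of $N$ lines with total multiplicity $M$.*

*(a) Let $g$ be a gap between lines of multiplicities $a,b$, and put $c=M-a-b$. Then*
$$\cos g\ge\frac{c}{\sqrt{(a+c)(b+c)}},$$
*with equality if and only if $N\le3$. In particular $g\le90^\circ$, with equality exactly when $N=2$.*

*(b) If $b=1$, then $\cos^2g$ equals $0$ for $c=0$ and $\frac1{2a+2}$ for $c=1$. It is at least $\frac4{3a+6}$ for $c\ge2$, and at least $\frac9{4a+12}$ for $c\ge3$.*

*(c) A pencil of three lines that contains a light line has type $(k,1,1)$, $k\ge1$, and is symmetric in the first line. Its gaps are $\gamma,\varphi,\gamma$, where $\cos^2\gamma=\frac1{2k+2}$ and $\cos\varphi=\frac k{k+1}$.*

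*(d) A gap between two light lines is $90^\circ$, $60^\circ$ or $45^\circ$ in a pencil of two, three or four light lines. It has cosine $2/3$ in the pencil $(2,1,1)$. In every other pencil its cosine is at least $3/4$. If $M\ge9$, it is less than $30^\circ$.*

*(e) Suppose the pencil consists of a line of multiplicity $a$, two light lines at angles $\pm\theta$ to it, and its perpendicular with multiplicity $l\ge0$. Then $\tan^2\theta=\frac{2a+1}{2l+1}$.*

*Proof.* (a) For $N=2$ this is (4). Otherwise place the two lines at $0$ and $-g$, and the others at $\theta_j\in(0,\pi-g)$. Put $\kappa=\cot g$ and $t_j=\kappa+\cot\theta_j>0$. We have $\cot(\theta_j+g)=\kappa-(1+\kappa^2)/t_j$. So equations (4) for the two lines read
$$\sum m_jt_j=(b+c)\kappa,\qquad\sum \frac{m_j}{t_j}=\frac{(a+c)\kappa}{1+\kappa^2}.$$
Thus $\kappa>0$, and the Cauchy–Schwarz inequality gives the claim. Equality requires all $t_j$ to coincide.

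Parts (b)–(d) follow from (a) and Theorem C. For (e), equation (4) at a light line is $a\cot\theta+\cot2\theta-l\tan\theta=0$. ∎

## 4. Rank three

We prove Theorem A for $n=3$ by induction on the total multiplicity. Let $\mathcal A$ be irreducible of rank three. If all its vectors are light, it is Coxeter by Theorem C. So we assume that $\mathcal A^-\neq\emptyset$.

The planes of $\mathcal A$ cut the unit sphere in great circles, which we call *lines*. Each vertex carries a pencil. It is *double* or *triple* if it lies on exactly two or three lines. By Lemma 3.2(a), the right angles of chambers are exactly the angles at double points. The *equator* of a point is its polar great circle.

### 4.1. Preliminaries

The first lemma applies to every irreducible real locus configuration of rank three. The passage from non-obtuse to simplicial chambers is also used in [BPV].

**Lemma 4.1.** *Every chamber is a triangle with at most one right angle, and its sides are shorter than $90^\circ$. In particular, no two double points are adjacent.*

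*Proof.* A convex spherical $s$-gon has angle sum greater than $(s-2)180^\circ$. All angles are at most $90^\circ$, so $s=3$.

Suppose a triangle has right angles at both ends of a side on a line $\ell$. Its third vertex is a pole of $\ell$. The next triangle along $\ell$ has the same third vertex, so it too has two right angles. Continuing, we find that all other lines are perpendicular to $\ell$, contrary to irreducibility. The bound on the sides follows from the law of cosines for angles. ∎

**Lemma 4.2.** *One of the following holds.*

*(I) All heavy lines are mirrors of $\mathcal A$.*

*(II) $\mathcal A^-$ is $A_3(k)$ or $C_3(m,l)$, and all lines of multiplicity at least $3$ are mirrors of $\mathcal A$. Moreover, $\mathcal A^-$ has a chamber $D$ with the following three corners: a right angle; an angle of $60^\circ$ or $45^\circ$ between two mirrors of $\mathcal A$; and a corner cut by a light line of $\mathcal A$.*

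*Proof.* Suppose first that $\mathcal A^-$ is not irreducible of rank three. Then all heavy lines pass through one point $O$, except possibly the equator of $O$. If the equator is heavy, it is a mirror by Theorem C.

Let $\ell$ be a heavy line through $O$, with reflection $s$. At a vertex of $\ell$ other than $\pm O$, the only possible heavy lines are $\ell$ and the equator. By Theorem C, $\ell$ is a mirror of that pencil. So $\mathcal A$ and $s\mathcal A$ have the same set $\mathcal B$ of lines missing $O$, with the same multiplicities.

Let $\ell'$ be a great circle through $O$ that is not perpendicular to some $\beta\in\mathcal B$. Equation (4) for $\beta$ at $\beta\cap\ell'$ determines the multiplicity of $\ell'$, possibly zero, from $\mathcal B$. By irreducibility, at most one great circle through $O$ is perpendicular to all of $\mathcal B$. Hence the multiplicities of $\mathcal A$ and $s\mathcal A$ differ on at most one great circle. Their difference is odd under $s$, so it vanishes. This gives (I).

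Now suppose that $\mathcal A^-$ is irreducible of rank three. By induction it is Coxeter, $A_3(k)$ or $C_3(m,l)$. In the Coxeter case Theorem C gives (I). In the other cases the heavy lines of $\mathcal A^-$ are mirrors of $\mathcal A^-$, and hence of $\mathcal A$. Take $D$ with walls
$$f-e_1,\ e_1-e_2,\ e_2-e_3\qquad\text{or}\qquad f-e_1,\ e_1-e_2,\ e_2 .$$
The first two walls meet at an angle $\gamma$ with $\cos^2\gamma=\frac1{2k+2}$. In $\mathcal A$ they have multiplicities $2$ and $k+1$, and their pencil has a further line of multiplicity $2$. If $\gamma$ were a gap of $\mathcal A$, Lemma 3.2(a) would give $\cos^2\gamma\ge\frac1{k+3}$. This is false for $k\ge2$, so a light line cuts this corner. ∎

### 4.2. Crowns

Let $p\ge3$, $a\ge1$, $b\ge2$ be integers. A *crown of type $(p;a,b)$* is a pair of triangles $OX_0X_1$ and $OX_0X_1^*$ of $\mathcal A$ with the following properties.

- They are mirror images in $OX_0$, with angle $\omega=\pi/p$ at $O$ and a right angle at $X_0$.
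- The lines $OX_1$ and $OX_1^*$ are mirrors of $\mathcal A$ of multiplicity $b$. The pencils at $X_1$ and $X_1^*$ have type $(b,1,1)$.
- The line $OX_0$ has multiplicity $a$. It is a mirror of the pencil at $X_2$, where $X_0X_1X_2$ is the other triangle on the edge $X_0X_1$.

The path $X_0X_1X_2$ begins a billiard path $X_0X_1X_2X_3$ in the lune $\Lambda$ between the meridians $OX_0$ and $OX_1$. Unfolding this path to a great circle puts $X_j$ at longitude $j\omega$. Thus $X_j$ lies before, on or beyond the equator of $O$ according as $j<p/2$, $j=p/2$ or $j>p/2$.

The path meets the side of $\Lambda$ at $X_j$ in an angle $\gamma_j$ with $\cos\gamma_j=\cos|OX_0|\sin j\omega$. Lemma 3.2(c) at $X_1$ then gives
$$\cos^2\gamma_j=\frac{\sin^2j\omega}{(2b+2)\sin^2\omega}. \tag{6}$$

**Lemma 4.3.** *Suppose $\mathcal A$ has a crown of type $(p;a,b)$.*

*(i) If $p=3$, then $\mathcal A=A_3(b)$.*

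*(ii) If $p=4$, then $\mathcal A=C_3(a,l)$ for some $l\ge0$.*

*(iii) $p\ne5$.*

*(iv) If $p=6$, then $X_2$ is not triple. If $p\ge7$, then $X_2$ and $X_3$ are not both triple.*

*Proof.* (i) There are three mirrors of multiplicity $b$ through $O$, and $\Lambda$ is a fundamental domain for their group. Let $s$ be the reflection in the one that does not bound $\Lambda$. The symmetry $-s$ preserves $\Lambda$ and exchanges
$$O\leftrightarrow-O,\qquad X_0\leftrightarrow X_3,\qquad X_1\leftrightarrow X_2 .$$
The triangles $OX_0X_1$, $X_0X_1X_2$ and their images fill $\Lambda$. So $\mathcal A$ consists of the three mirrors and the three images of the light line $X_0X_1$. This is $A_3(b)$.

For (ii) and (iv) we use the following observation.

*Suppose $p=2j$ with $j\in\{2,3\}$, that $X_{j-2}X_{j-1}X_j$ is a triangle of $\mathcal A$, and that $X_{j-1}$ is triple. Then the pencil at $X_j$ is as in Lemma 3.2(e), with axis $OX_j$ and $\theta=\gamma_j$.*

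Indeed, the next triangle is $X_{j-1}X_jY$, with $Y$ on the meridian $OX_{j-1}$. Let $E$ be the point of this meridian on the equator. If $Y$ lay before $E$, the right triangle $YEX_j$ would have an acute angle at $Y$, since $|EX_j|=\omega<90^\circ$. Then $X_{j-1}X_jY$ would be obtuse at $Y$, which is impossible. So no line through $X_j$ lies strictly between $X_jX_{j-1}$ and the equator. The pencil is symmetric in $OX_j$, and the observation follows.

(ii) By the observation and (6),
$$b=\tan^2\gamma_2=\frac{2a+1}{2l+1},$$
where $l\ge0$ is the multiplicity of the equator. The triangles $OX_0X_1$, $X_0X_1X_2$ and $X_1X_2Y$ cover $\Lambda$ as far as the equator. The same holds on the other side of $OX_0$. These two regions together form a fundamental domain for the group generated by the two mirrors and $-1$. This determines all lines and multiplicities, and they are those of $C_3(a,l)$.

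(iii) If $p=5$, the two mirrors generate all five lines through $O$, so $a=b$. By (6),
$$\cos^2\gamma_2=\frac{3+\sqrt5}{4(b+1)}.$$
This is irrational, so by Lemma 3.2(e) the symmetric pencil at $X_2$ has at least five lines. Since $b\ge2$, Lemma 3.2(b) gives
$$\cos^2\gamma_2\ge\frac9{4(b+3)}\ge\frac{27}{20(b+1)}.$$
This is a contradiction, as $3+\sqrt5<27/5$.

(iv) Suppose $X_2$ is triple. Then it has type $(a,1,1)$, and $X_1X_2X_3$ is a triangle of $\mathcal A$. If $p\ge7$ and $X_3$ is triple, then $\gamma_3=\gamma_1$. This contradicts (6), because $\omega<3\omega<90^\circ$.

If $p=6$, then (6) at $X_2$ gives $b=3a+2$. At $X_3$, the observation and (6) give $\frac{b-1}2=\frac{2b+1}{2l+1}$. Hence $2l+1=4+\frac6{3a+1}$, which is not an integer for $a\ge1$. ∎

### 4.3. Light triangles

Call a triangle *light* if its three sides are light.

**Proposition 4.4.** *If $\mathcal A$ has a heavy line and a light triangle, then $\mathcal A=C_3(1,0)$.*

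*Proof.* The angles of a light triangle $T=PQR$ sum to more than $180^\circ$. By Lemma 3.2(d), one of them, say $P$, is right. Then $\cos^2Q+\cos^2R<1$. Assuming $Q\ge R$, there are three possibilities:
$$(\cos Q,\cos R)=\bigl(\tfrac23,\tfrac1{\sqrt2}\bigr),\qquad(\cos Q,\cos R)=\bigl(\tfrac23,\tfrac23\bigr),\qquad Q=60^\circ\text{ and }R>30^\circ .$$

Let $PRQ_1$ be the triangle across $PR$, with angle $R_1$ at $R$. Let $QRS$ be the triangle across $QR$, with angles $Q_2$ at $Q$ and $R_2$ at $R$. Spherical trigonometry gives
$$\cos Q_1=\cos Q\,\frac{\sin R_1}{\sin R},\qquad \cos S=\sin Q_2\sin R_2\cot Q\cot R-\cos Q_2\cos R_2. \tag{7}$$

**The first possibility.** The pencil at $Q$ is $(2,1,1)$, and that at $R$ has four light lines. So $\cos^2Q_2=1/6$ and $R_2=45^\circ$, and (7) gives $\cos^2S=1/12$. But $S$ is a gap between multiplicities $2$ and $1$. This contradicts Lemma 3.2(b).

**The second possibility.** Both pencils are $(2,1,1)$, and (7) gives $S=60^\circ$ and $\cos^2Q_1=2/3$. The points $S,R,Q_1$ lie in this order on the heavy line through $R$. The law of cosines gives $\cos^2|SR|=3/5$ and $\cos^2|RQ_1|=2/5$. Hence $|SQ_1|=90^\circ$.

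No other heavy line crosses the interior of this segment. Lemma 4.1 applied to $\mathcal A^-$ therefore excludes case (II), so $SQ_1$ is a mirror.

By symmetry, the third vertex of the triangle across $PQ$ is also at distance $90^\circ$ from $S$. Hence the fourth triangle at $P$ has its hypotenuse on the equator of $S$, which is perpendicular to $SQ_1$. Lemma 3.2(e) now applies at $Q_1$. It gives $\frac12=\frac5{2l+1}$, which is impossible.

**The third possibility.** We now know that every light triangle has a double point $P$, a vertex $Q$ on exactly three lines, all light, and a third angle $\varphi>30^\circ$ at $R$. We first determine the pencil at $R$. Its total multiplicity is at most $8$.

Suppose this pencil has a heavy line and at least four lines. Consider the maximal run of consecutive light lines that contains $RP$ and $RQ$. If the run continues past a side of $T$, the triangle across that side is light. Its angle at $R$ has cosine at least $3/4$, so its other angles are $90^\circ$ and $60^\circ$. It is therefore the mirror image of $T$. Repeating this argument shows that all gaps within the run equal $\varphi$.

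The run has at most three lines. Otherwise $\delta$ has consecutive simple zeros $\theta_0,\theta_0+\varphi,\theta_0+2\varphi,\theta_0+3\varphi$. By (5),
$$\int_I\bigl(U^-(\theta+\varphi)-U^-(\theta)\bigr)\,\delta(\theta)\,\delta(\theta+\varphi)\,d\theta=0$$
for both $I=(\theta_0,\theta_0+\varphi)$ and $I=(\theta_0+\varphi,\theta_0+2\varphi)$. So the first factor vanishes somewhere in each interval. This is impossible, because $U^-$ is strictly convex between its poles.

If the pencil had several heavy lines, there would be two perpendicular ones, or three of multiplicity $2$. By Theorem C they would be mirrors of the pencil, and $M\le8$ would force the type $(2,1,1,2,1,1)$. In that case (5) gives $\delta=\text{const}\cdot\sin^22\theta\,(6\cos^22\theta-1)$. Then $\sin\varphi=1/\sqrt6<1/2$, a contradiction.

So the pencil has type $(b,1,1,1)$. Lemma 3.2(e) gives $\sin^2\varphi=\frac3{2b+4}$, whence $b\le3$. The complete list for $R$ is as follows.

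| Pencil at $R$ | $\cos^2\varphi$ |
|---|---|
| three, four or five light lines | $1/4,\ 1/2,\ \cos^236^\circ$ |
| $(b,1,1)$ with $b\ge2$ | $b^2/(b+1)^2$ |
| $(b,1,1,1)$ with $b=2,3$ | $5/8,\ 7/10$ |

These values are distinct, so $\varphi$ determines the pencil.

Suppose all lines at $R$ are light. Then the three neighbours of $T$ are light mirror images of $T$. By the table, their vertices again carry only light lines. By connectedness all lines of $\mathcal A$ are light, contrary to assumption.

Suppose $R$ has type $(b,1,1,1)$ and $RS$ is its heavy line. Then $Q_2=60^\circ$ and $R_2=90^\circ-\varphi$, and (7) gives
$$\cos^2S=\frac{(b-1)^2}{6(b+2)}.$$
This is $1/24$ for $b=2$ and $2/15$ for $b=3$. Both values contradict Lemma 3.2(b).

In the remaining cases $RQ_1$ has multiplicity $b$. The triangle $PQR^*$ across $PQ$ is a light mirror image of $T$, so $R^*$ and $R$ have pencils of the same type. The triangles $PRQ_1$ and $PR^*Q_1$ are then mirror images too. Comparing the gaps at $R$ and $R^*$ shows that $R^*Q_1$ also has multiplicity $b$.

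Thus at $Q_1$ there are consecutive lines of multiplicities $b,1,b$, with equal gaps $\omega$. By (7),
$$\cos2\omega=\frac{b-3}4\ \text{ for type }(b,1,1),\qquad \cos2\omega=\frac{2b-5}6\ \text{ for type }(b,1,1,1).$$
Since $2\omega$ is a gap of $\mathcal A^-$, it is at most $90^\circ$. So $b\ge3$, and both heavy lines are mirrors by Lemma 4.2. Hence $2\omega=\pi/r$ for an integer $r\geq2$. Its cosine is rational, so it is $0$ or $1/2$.

This leaves only type $(b,1,1)$ with $b=3$ or $b=5$. We obtain a crown with $(O,X_0,X_1,X_2)=(Q_1,P,R,Q)$, of type $(4;1,3)$ or $(6;1,5)$. The vertex $X_2$ is triple, so Lemma 4.3 excludes the second type. The first gives $C_3(1,0)$. ∎

### 4.4. No light triangles

Now suppose that every triangle has a heavy side. In case (II), let $D$ be the chamber given by Lemma 4.2. In case (I), let $D$ be any chamber of $\mathcal A^-$. It is then a fundamental domain for the group generated by the heavy reflections. If it is a single triangle of $\mathcal A$, then $\mathcal A$ is Coxeter.

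So we may assume that $D$ contains at least two triangles of $\mathcal A$. Each has a side on $\partial D$. The region $D$ has at most three corners. A boundary vertex that is not a corner lies on one heavy line, and on one light line for each edge entering $D$ from it.

**Suppose $D$ has an interior vertex**, lying on $N$ lines. The $2N$ triangles at this vertex have their third sides on $\partial D$, so they fill $D$. Each of the $2N$ boundary vertices is therefore a corner or a double point. Double points are never adjacent, so $N=3$, and corners alternate with double points.

The six triangles have angle $60^\circ$ at the centre and are congruent. So $D$ is equilateral. We must be in case (I), and $D$ is an octant whose corners are bisected. By Lemma 3.2(e), its three sides have equal multiplicities. Hence $\mathcal A$ is Coxeter of type $B_3$.

**Suppose $D$ has no interior vertex.** Then $D$ is a polygon triangulated by light *diagonals*. Every triangle has a boundary side, so the dual tree is a path. Its two end triangles, the *ears*, have their tips at corners $O_1,O_2$ of $D$. If there is a third corner, we call it $Z$. It meets at least one diagonal. In case (II), $Z$ is the corner cut by a light line.

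A *middle diagonal* at a vertex is one that lies between two other diagonals at that vertex. Both triangles adjacent to it have two diagonal sides. Hence:

(∗) A middle diagonal is not a side of an ear, and its far end meets no other diagonal.

Let $OX_0X_1$ be an ear with tip $O$. The next triangle has a boundary side, so one end of $X_0X_1$, say $X_0$, meets no other diagonal. Unless one end is $Z$, the point $X_0$ is double and $X_1$ is not. There are thus three kinds of ear.

1. The diagonal $X_0X_1$ ends at $Z$.
2. Neither end is a corner, $X_0$ is double, and $X_1$ meets exactly two diagonals.
3. Neither end is a corner, $X_0$ is double, and $X_1$ meets at least three diagonals.

In kinds 2 and 3 the angle at $O$ is acute. In kind 3, the second diagonal at $X_1$ ends at a neighbour of $X_0$. By (∗) and Lemma 4.1, this neighbour is $Z$, and $X_1Z$ is the only diagonal at $Z$.

*Suppose some ear is of kind 2.* In both cases (I) and (II), the sides at its tip are mirrors meeting at an angle $\pi/p$ with $p\ge3$. The ear and its mirror image in $OX_0$ form a crown. By Lemma 4.3, it remains only to exclude $p\ge6$.

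If $p\ge6$, we are in case (I), and $D$ is a lune or a triangle with two right angles. In the triangular case the other ear has a right angle at its tip, so it is of kind 1. Then the side of $D$ on the equator of $O$ is a single edge, and by (∗) the corner $Z$ is not the far end of a middle diagonal. In either case, every diagonal joins the two sides through $O$, and the far end of every middle diagonal is double.

Two consecutive middle diagonals would give adjacent double points. So a non-corner vertex meets at most three diagonals. If it meets three, the middle one is perpendicular to both sides through $O$, and so lies on the equator. Therefore every non-corner vertex before the equator is double or triple. In particular $X_2$ is triple, and so is $X_3$ if $p\ge7$. This contradicts Lemma 4.3(iv).

*Suppose no ear is of kind 2.* There are two possibilities.

- Both ears are of kind 1. Then all triangles contain $Z$, and the other ends of the diagonals are consecutive double points. So there is only one diagonal, the altitude from $Z$.
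- One ear is of kind 3. By (∗) so is the other, with the same vertex $X_1$. This vertex meets exactly three diagonals.

Either way, each ear has a right angle away from its tip, so $O_1$ and $O_2$ are acute. This excludes case (II). Hence $D$ is a Coxeter triangle with angles $O_1=\pi/p$, $O_2=\pi/3$ and $Z=\pi/2$, where $p\in\{3,4,5\}$.

In the second possibility, the two triangles on the edge $X_1Z$ are right triangles. Their angles at $X_1$ are less than $45^\circ$ by Lemma 3.2(d), and their angles at $Z$ sum to $90^\circ$. One of them has angle sum less than $180^\circ$, which is impossible.

In the first possibility, the altitude divides $Z$ into angles $\theta$ and $90^\circ-\theta$, where
$$\tan^2\theta=\frac{\cos^2O_1}{\cos^2O_2}=4\cos^2\frac\pi p .$$
By Lemma 3.2(e) this is a quotient of odd integers, so $p=3$. The heavy lines then form the Coxeter configuration $A_3$, and the altitudes complete it to $B_3$.

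This proves Theorem A in rank three. ∎

## 5. Higher rank

Let $\mathcal A$ be irreducible and not Coxeter, of rank at least four. By irreducibility, every pencil with at least three lines lies in an irreducible subsystem of rank three. By Section 4, every heavy vector is therefore a mirror of $\mathcal A$.

Some pencil is not Coxeter. So some subsystem is a deformed $A_3$ or $C_3$, and there is a pencil of type $(k,1,1)$ with $k\ge2$. Choose $k$ maximal. A *$k$-pair* consists of the two light vectors $\beta,\beta'$ of such a pencil, scaled so that
$$|\beta|^2=|\beta'|^2=k+1,\qquad(\beta,\beta')=k.$$
The third vector of the pencil is the mirror $\beta-\beta'$.

An irreducible subsystem of rank three containing a $k$-pair is either $A_3(k)$, or $C_3(m,l)$ with $2m+1=k(2l+1)$. In the second case we call it a *$C$-subsystem*. In both cases we may choose the notation so that the pair is $(e_1-f,\,e_2-f)$. The only other candidate is the pencil $\{e_1,e_1\pm f\}$ of $C_3(k,0)$. That configuration also contains a pencil $(2k+1,1,1)$, so it is excluded by the maximality of $k$.

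Consequently, any $\gamma\in\mathcal A$ that is not orthogonal to both $\beta$ and $\beta'$ appears in the following table, up to scaling $\gamma$ and exchanging $\beta,\beta'$.

| Location of $\gamma$ | $\gamma$ | $(\gamma,\gamma)$ | $(\gamma,\beta),\ (\gamma,\beta')$ |
|---|---|---|---|
| the pencil | $e_1-f$ | $k+1$ | $k+1,\ k$ |
| the pencil | $e_1-e_2$ | $2$ | $1,\ -1$ |
| $A_3(k)$ | $e_1-e_3$ | $2$ | $1,\ 0$ |
| $A_3(k)$ | $e_3-f$ | $k+1$ | $k,\ k$ |
| $C$-subsystem | $e_1+e_2$ | $2$ | $1,\ 1$ |
| $C$-subsystem | $e_1$ | $1$ | $1,\ 0$ |
| $C$-subsystem | $-f$ | $k$ | $k,\ k$ |
| $C$-subsystem | $-e_1-f$ | $k+1$ | $k-1,\ k$ |

For a unit vector $\gamma\in\mathcal A$ with products $x,x'$, the table shows:

(†) If $|x-x'|=1$ or $\max(|x|,|x'|)=1$, then $\{|x|,|x'|\}=\{0,1\}$. If $x=0$, then $|x'|\le1$.

**Lemma 5.1.** *A $k$-pair lies in at most one $C$-subsystem.*

*Proof.* Suppose $(\beta_1,\beta_2)$ lies in two, with $\beta_i=e_i-f=e_i'-f'$. Put
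$$\epsilon=k-(f,f')=\tfrac12|f-f'|^2>0 .$$
We test vectors against the $k$-pair $(e_1+f,\,e_2+f)=(\beta_1+2f,\,\beta_2+2f)$.

The unit vector $e_1'=\beta_1+f'$ has products $1-2\epsilon$ and $-2\epsilon$. By (†), $\epsilon=1/2$. The vector $e_1'+f'$, of squared length $k+1$, then has products $k-1$ and $k-2$.

The scale-invariant quantity $(x-x')^2/|\gamma|^2$ equals $1/(k+1)$ only in the first and last rows of the table. There the products are $(k+1,k)$ and $(k-1,k)$. Neither matches. ∎

Choose a $k$-pair $(\beta_1,\beta_2)$, lying in a $C$-subsystem if any $k$-pair does. Extend it to a maximal family $\beta_1,\dots,\beta_r$ in which any two vectors form a $k$-pair. We define a subconfiguration $\mathcal B\subset\mathcal A$ and a set $\Omega\subset\mathcal B$.

*If there is no $C$-subsystem*, put $\Omega=\{\beta_i\}$ and $\mathcal B=\{\beta_i,\ \beta_i-\beta_j\}$. Then $\mathcal B$ is $A_r(k)$.

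*Otherwise*, write $\beta_1=e_1-f$ and $\beta_2=e_2-f$ in the $C$-subsystem. For $j\ge3$ put $x=(e_1,\beta_j)$. Applying (†) to the pair $(\beta_2,\beta_j)$ gives $|x|\le1$. Applying it to $(\beta_1,\beta_j)$ then gives $x=0$.

It follows that $(f,\beta_j)=-k$ for all $j$. So the vectors $e_j=\beta_j+f$ are orthonormal and orthogonal to $f$. The mirrors $\beta_i-\beta_j=e_i-e_j$ permute them and fix $f$. Hence $\mathcal A$ contains $\mathcal B=C_{r+1}(m,l)$. Put $\Omega=\{\pm e_i-f\}$. Any two of these vectors with different indices form a $k$-pair, whose $C$-subsystem lies in $\mathcal B$.

In both cases $\Omega$ has the same span as $\mathcal B$, and the graph of $k$-pairs on $\Omega$ is connected.

Suppose $\gamma\in\mathcal A\setminus\mathcal B$ is not orthogonal to some $\beta\in\Omega$. Let $\beta'$ be any neighbour of $\beta$ in this graph. By Lemma 5.1 and our choice of $(\beta_1,\beta_2)$, the subsystem spanned by $\beta,\beta',\gamma$ is $A_3(k)$.

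If $\gamma$ is light, then after scaling it forms $k$-pairs with both $\beta$ and $\beta'$. By connectedness it forms a $k$-pair with every element of $\Omega$. This contradicts the maximality of the family.

If $\gamma$ is heavy, it is proportional to $\beta-\beta''$, where $\beta''$ is the third light vector of this $A_3(k)$. By the preceding paragraph, $\beta''\in\mathcal B$. Up to scaling, the only vectors of $\mathcal B$ making the angle $\arccos\frac k{k+1}$ with $\beta$ are its neighbours in $\Omega$. So $\gamma\in\mathcal B$, again a contradiction.

Thus $\mathcal A\setminus\mathcal B$ is orthogonal to $\mathcal B$. By irreducibility $\mathcal A=\mathcal B$. This completes the proof of Theorem A. ∎

## 6. Hadamard's problem

Affine locus configurations are defined by (1), with each $(\beta,x)$ replaced by an affine function $\ell_\beta(x)=(\beta,x)+d_\beta$, and $\alpha^\perp$ by $\{\ell_\alpha=0\}$ [CFV, §5]. Over the reals they give nothing new.

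**Proposition 6.1.** *The hyperplanes of a finite real affine locus configuration have a common point.*

*Proof.* Group the terms of the locus equations at a hyperplane $H$ according to their poles on $H$. Each group vanishes separately. So each pencil of hyperplanes through a subspace of codimension two is a locus configuration.

The hyperplanes parallel to $H$ contribute constants, whose sum must also vanish. If $H$ is outermost in its parallel class, these constants all have the same sign. Hence no two hyperplanes are parallel.

Suppose there is no common point. Choose a minimal subfamily with empty intersection, and let $E$ be the span of its normals. This subfamily bounds a simplex in $E$. Therefore the function
$$F=\sum_{\alpha\in E}m_\alpha\log|\ell_\alpha|$$
has a critical point in some bounded chamber in $E$.

In $|\nabla F|^2$, group the cross terms by pencils. The sum for one pencil is a homogeneous rational function of degree $-2$ on a plane, with simple poles. Its residues vanish by (4), so it is zero. Hence
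$$|\nabla F|^2=\sum_{\alpha\in E} m_\alpha^2|\alpha|^2/\ell_\alpha^2>0,$$
a contradiction. ∎

Consider the equation $(\Box_{N+1}+u(x_1,\dots,x_n))\phi=0$. By [CFV, §6], if it satisfies Huygens' principle and its Hadamard coefficients are rational, then $u$ is the potential of an affine locus configuration. Conversely, every such potential gives Huygens' principle for all large odd $N$. Combining this with Proposition 6.1 and Theorem A gives the following.

**Corollary D.** *Suppose that $(\Box_{N+1}+u)\phi=0$ satisfies Huygens' principle, that its Hadamard coefficients are rational, and that all poles of $u$ lie on hyperplanes defined over $\mathbb R$. Then, after a Euclidean motion, $u$ is a sum of potentials in mutually orthogonal sets of variables. Each summand is the potential of a Coxeter configuration with integer multiplicities, of $A_r(k)$, of $C_r(m,l)$, or of a real planar (Berest–Lutsenko) locus configuration. Conversely, every such sum gives Huygens' principle for all large odd $N$.*

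## References

- [B] Yu. Berest, *Solution of a restricted Hadamard problem on Minkowski spaces*, Comm. Pure Appl. Math. 50 (1997).
- [BC] Yu. Berest, O. Chalykh, *Deformed Calogero–Moser operators and ideals of rational Cherednik algebras*, arXiv:2002.08691.
- [BL] Yu. Berest, I. Lutsenko, *Huygens' principle in Minkowski spaces and soliton solutions of the Korteweg–de Vries equation*, Comm. Math. Phys. 190 (1997).
- [BPV] M. de Borbon, D. Panov, A. P. Veselov, *Euclidean ∨-systems and real PK arrangements*, arXiv:2607.04859.
- [CFV] O. Chalykh, M. Feigin, A. P. Veselov, *Multidimensional Baker–Akhiezer functions and Huygens' principle*, Comm. Math. Phys. 206 (1999), 533–566.
- [CV2] O. Chalykh, A. P. Veselov, *Locus configurations and ∨-systems*, Phys. Lett. A 285 (2001), 339–349.
- [DG] J. J. Duistermaat, F. A. Grünbaum, *Differential equations in the spectral parameter*, Comm. Math. Phys. 103 (1986), 177–240.
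- [FJ] M. Feigin, D. Johnston, *A class of Baker–Akhiezer arrangements*, arXiv:1212.3597.
- [GN] P. G. Grinevich, S. P. Novikov, *Singular finite-gap operators and indefinite metrics*, Russian Math. Surveys 64 (2009).
- [M] G. Muller, *2D locus configurations and the charged trigonometric Calogero–Moser system*, arXiv:1012.5287.
- [O] F. W. J. Olver, *Asymptotics and Special Functions*, Academic Press, 1974.
- [SV] A. N. Sergeev, A. P. Veselov, *Deformed quantum Calogero–Moser problems and Lie superalgebras*, Comm. Math. Phys. 245 (2004).
- [T1] K. Taniguchi, *On the symmetry of commuting differential operators with singularities along hyperplanes*, arXiv:math-ph/0309011.
- [T2] K. Taniguchi, *Deformation of two body quantum Calogero–Moser–Sutherland models*, arXiv:math-ph/0607053.
- [W] G. N. Watson, *A Treatise on the Theory of Bessel Functions*, 2nd ed., Cambridge University Press, 1944.
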